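\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\dv}{div}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\cR}{\mathcal R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\jb}[1]{\langle #1\rangle}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}

\title{The sharp threshold between stability and blow-up of line solitons\\ for the Novikov-Veselov equation on a cylinder}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
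\maketitle

\begin{abstract}
We consider the Korteweg-de Vries soliton $-2\kappa^2\sech^2\kappa x$ as a solution of the Novikov-Veselov (NV) equation at an arbitrary real energy $E$, under perturbations of period $\ell$ in the transverse variable. We prove that it is orbitally stable in $L^2$ if and only if $\kappa^2+E<\pi^2/\ell^2$. Below this threshold all nearby solutions are global. At and above it, there are arbitrarily small perturbations which \emph{blow up} in finite time, with the lump profile and the square-root rate conjectured by Kazeykina and Klein.
\end{abstract}

\section{Introduction}
This paper is concerned with the transverse stability of solitons of the Novikov-Veselov (NV) equation
\begin{equation}\label{NV}
\partial_tv=\cN(v):=4\Re\big(4\partial^3v+\partial(vw)-E\partial w\big),\qquad \bar\partial w=-3\partial v .
\end{equation}
Here $v$ is real, $E\in\R$, $z=x+iy$, $\partial=\frac12(\partial_x-i\partial_y)$ and $\bar\partial=\frac12(\partial_x+i\partial_y)$. We pose (\ref{NV}) on the cylinder $\R\times(\R/\ell\Z)$. With $\zeta=\xi+i\eta$ the variable dual to $z$, the function $w$ is defined by $\hat w=-3(\bar\zeta/\zeta)\hat v$. If $w$ is viewed as the vector $(\Re w,\Im w)$, then
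\[
\cN(v)=2\big[\partial_x(\partial_x^2-3\partial_y^2)v+\dv((v-E)w)\big].
\]

For functions of $x$ alone one has $w=-3v$, and (\ref{NV}) becomes the Korteweg-de Vries (KdV) equation. It therefore has the line solitons
\begin{equation}\label{sol}
v_\kappa(x-ct),\qquad v_\kappa(x)=-2\kappa^2\sech^2\kappa x,\qquad c=-8\kappa^2-6E,\qquad \kappa>0 .
\end{equation}
Kazeykina and Klein \cite{KK} computed perturbations of (\ref{sol}) on a periodic domain. They conjectured that for moderate $|E|$ small solitons are stable and large ones blow up, and that the blow-up is the collapse of the lump
\begin{equation}\label{Q}
Q(z)=-\frac{8}{(1+|z|^2)^2}
\end{equation}
on the scale $\sqrt{T-t}$. They also conjectured stability of small solitons for $E\gg1$ and of all solitons for $E\ll-1$. No value was proposed for the threshold.

We solve the orbital stability problem on the cylinder for all values of $E$, $\kappa$ and $\ell$. If
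\begin{equation}\label{thr}
\kappa^2+E<\pi^2/\ell^2,
\end{equation}
then solutions which start near $v_\kappa$ in $L^2$ are global and stay near its translates (Theorem \ref{stab}). If (\ref{thr}) fails, the case of equality included, then $v_\kappa$ is a limit of smooth data which blow up in the conjectured way (Theorem \ref{blow}). Condition (\ref{thr}) says that $E$ lies below the spectrum of $-\Delta+v_\kappa$ on functions that are \emph{antiperiodic} in $y$. In particular, it allows $E\geq0$.

The main obstacle to stability is that the mass and the energy of NV have no sign. We replace them by perturbation determinants of the Schr\"odinger operator with twisted boundary conditions. A combination of two determinants is a Lyapunov functional for the soliton in a norm close to that of $H^{-1}$. Averages of other determinants control the high frequencies.

Section \ref{review} recalls earlier results. Section \ref{tools} contains the local theory and the conserved quantities. Stability is proved in Section \ref{below} and blow-up in Section \ref{above}. In Section \ref{conc} we compare the outcome with the conjectures of \cite{KK}.

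\section{Review of known results}\label{review}
\subsection{Symmetries and the Manakov triple}
Equation (\ref{NV}) is invariant under translations and under $(z,t)\mapsto(-z,-t)$. The scaling $v\mapsto\lambda^2v(\lambda z,\lambda^3t)$ replaces $(E,\kappa,\ell)$ by $(\lambda^2E,\lambda\kappa,\ell/\lambda)$. \emph{In all proofs we take $\ell=2\pi$}, so that (\ref{thr}) reads $\kappa^2+E<1/4$.

The integrable structure \cite{M,NV,G} is the following. Put
\[
\cL=-\Delta+v-E,\qquad A=2(\partial_x^3-3\partial_x\partial_y^2)+2w\cdot\nabla ,
\]
and let $A^\dagger=-A-2\dv w$ be the formal transpose of $A$. Then, as an identity between operators,
\begin{equation}\label{triple}
\cN(v)=-A^\dagger\cL-\cL A .
\end{equation}
Indeed, $\bar\partial w=-3\partial v$ gives $(8\partial^3+2\partial\circ w)\cL-\cL(8\partial^3+2w\partial)=8v_{zzz}+2((v-E)w)_z$, and one adds the complex conjugate.

\subsection{Well-posedness and blow-up}
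On $\R^2$, local well-posedness in $H^s$ was proved for $s>1/2$ in \cite{A,KM}, for $s>-3/4$ and $E=0$ in \cite{AG}, and for $s>-1$ and all $E$ by Chapouto, Correia and Ramos \cite{CCR}. Adams and Gr\"unrock \cite{AG} also treat mean-zero data on the torus at $E=0$. They exploit the fact that the symbol of the nonlinearity is divisible by the resonance function, and so do we. At $E=0$ there are global solutions for data with $-\Delta+v\ge0$ \cite{MP,NPT}; this condition excludes the solitons (\ref{sol}). Taimanov and Tsarev \cite{TT} obtained rational blow-up solutions at $E=0$ by a double Moutard transformation.

\subsection{Line solitons}
For the Kadomtsev-Petviashvili (KP) equations, the formal limits of NV as $E\to\pm\infty$, the problem on the cylinder is well understood. All KP II line solitons are stable \cite{MT}. KP I line solitons are stable up to a critical speed and unstable beyond it \cite{Z,RT,Y}. These stability proofs use conserved quantities of definite sign.

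For NV, Croke, Mueller and Stahel \cite{CMS} found transverse instability at $E=0$ by numerical and formal methods, and \cite{KK} is numerical. We know of no earlier proof that an NV line soliton is nonlinearly stable under transverse perturbations.

We borrow several ideas. Killip, Vi\c san and Zhang \cite{KVZ} and Koch and Tataru \cite{KT} used spectral determinants as low-regularity conservation laws in one dimension. Killip and Vi\c san \cite{KV} used them to prove stability of KdV multisolitons. Our blow-up solutions are Moutard transforms, as in \cite{TT,Ch}. The idea of exhibiting a transverse instability by an exact solution is due to Zakharov \cite{Z}.

\section{Local solutions and conserved quantities}\label{tools}
Frequencies range over $\Gamma=\R\times\Z\subset\mathbb C$. The measure $d\zeta$ is $(2\pi)^{-2}$ times the product of Lebesgue and counting measure, and $D=-i\nabla$. We write $\jb{\cdot,\cdot}$ for the $L^2$ pairing and $H^\infty=\bigcap_sH^s$. The letters $N,L,K$ denote dyadic integers. Constants may depend on $E$ and $\kappa$.

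\subsection{Local well-posedness}
In Fourier variables (\ref{NV}) reads $v_t=-i\omega(D)v+\cB(v,v)$, where $\cB$ is the symmetric bilinear operator with symbol $i\rho$,
\[
\omega(\zeta)=2\Re\zeta^3-6E\,\frac{\Re\zeta^3}{|\zeta|^2},\qquad
\rho=-6\Re(\zeta\zeta_1\zeta_2)\frac{\zeta_1\cdot\zeta_2}{|\zeta_1|^2|\zeta_2|^2},\qquad\zeta=\zeta_1+\zeta_2 .
\]
The function $\Re\zeta^3/|\zeta|^2$ is odd and Lipschitz. Hence
\begin{equation}\label{res}
\omega(\zeta)-\omega(\zeta_1)-\omega(\zeta_2)=6\Re(\zeta\zeta_1\zeta_2)+O\big(\min(|\zeta|,|\zeta_1|,|\zeta_2|)\big).
\end{equation}

Let $I_1=[0,1)$ and $I_N=[N/2,N)$ for $N\ge2$. The modulation of $u(z,t)$ is the modulus of the time frequency of $e^{it\omega(D)}u$. Let $u_N$ be the part of $u$ with $|\zeta|\in I_N$, and $u_{N,L}$ the part of $u_N$ with modulation in $I_L$. Put
\[
\|u\|_{s,b}^2=\sum_NN^{2s}\Big(\sum_LL^b\|u_{N,L}\|_{L^2}\Big)^2 .
\]

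\begin{proposition}\label{lwp}
Let $s\ge s_0>0$. For real $v_0\in H^s$, equation (\ref{NV}) has a solution $v\in C([-T,T];H^s)$ with $v(0)=v_0$, where $T$ depends only on $s,s_0,E$ and $\|v_0\|_{H^{s_0}}$. It depends analytically on $v_0$. It is unique among functions whose $\|\cdot\|_{s_0,1/2}$ norm is finite locally in time, and this class contains all solutions that are continuous in $H^\infty$.
\end{proposition}

\begin{proof}
Let $\chi_T(t)$ be a smooth cut-off adapted to $[-T,T]$, $T\le1$. We use the standard linear estimates for these spaces, which are statements about the Besov spaces $B^b_{2,1}(\R;L^2)$ (see e.g.\ \cite{IK}). The norm $\|\cdot\|_{s,1/2}$ controls that of $C(\R;H^s)$. For $u_t=-i\omega(D)u+f$ one has $\|\chi_1u\|_{s,1/2}\lesssim\|u(0)\|_{H^s}+\|f\|_{s,-1/2}$. Moreover,
\begin{equation}\label{time}
\|\chi_Tu\|_{s,1/2}+T^{-1/8}\|\chi_Tu\|_{s,3/8}\lesssim\|u\|_{s,1/2},\qquad
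\|f\|_{s,-1/2}\lesssim T^{1/4}\|f\|_{L^2_tH^s}
\end{equation}
when $f$ is supported in $|t|\lesssim T$. The powers of $T$ come from the bounds $\|(\chi_Tu)_{N,L}\|_{L^2}\lesssim T^{1/2}\sup_t\|u_N\|_{L^2}$ and $\|f_{N,L}\|_{L^2}\lesssim(LT)^{1/2}\|f_N\|_{L^2}$ for $L\le1/T$.

The proposition follows by the contraction principle from
\begin{equation}\label{bil}
\|\cB(\chi_Tu,\chi_Tu')\|_{s,-1/2}\lesssim T^{1/8}\big(\|u\|_{s,1/2}\|u'\|_{s_0,1/2}+\|u\|_{s_0,1/2}\|u'\|_{s,1/2}\big).
\end{equation}
To prove (\ref{bil}), consider $\cB(u_{N_1,L_1},u'_{N_2,L_2})$ with $N_1\le N_2$.

\emph{The case $N_1=1$.} Here $\zeta_1=\xi_1\in(-1,1)$. Fix $\zeta$ and put $V=|\Re\zeta^2|$. Then $|\rho|\lesssim1+V/\jb\zeta$, and the derivative of $\omega(\xi_1)+\omega(\zeta-\xi_1)$ in $\xi_1$ is $-6\Re\zeta^2+O(\jb\zeta)$. If $V\lesssim\jb\zeta$, then $\rho$ is bounded. Otherwise $\rho^2\lesssim V$, and for a fixed output time frequency $\xi_1$ lies in a set of measure $O(\max(L_1,L_2)/V)$. In both cases the Cauchy-Schwarz inequality gives
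\[
\|\cB(u_{1,L_1},u'_{N_2,L_2})\|_{L^2}\lesssim(L_1L_2)^{1/2}\|u_{1,L_1}\|_{L^2}\|u'_{N_2,L_2}\|_{L^2}.
\]
The output frequency is comparable to $N_2$. By (\ref{time}), these terms satisfy (\ref{bil}).

\emph{The case $N_1\ge2$.} Let $(N_3,L_3)$ label the output, so that $N_3\lesssim N_2$. Put $n=\min N_j$ and $\Lambda=N_1N_2N_3$, and order the three modulations as $L_{\min}\le L_{\rm med}\le L_{\max}$. By (\ref{res}),
\begin{equation}\label{sym}
|\rho|\lesssim\min\Big(N_3,\frac{L_{\max}+n}{N_1N_2}\Big)\lesssim\Big(\frac{L_{\max}}{N_1}\Big)^{1/2}\varpi(L_{\max}),
\quad\varpi(L)=\min\Big(\frac L\Lambda,\frac\Lambda L\Big)^{1/2}+L^{-1/2}.
\end{equation}
Note that $\sum_L\varpi(L)\lesssim1$.

By duality and the oddness of $\omega$, we must estimate a symmetric trilinear integral over three frequencies with sum zero. By orthogonality, each frequency may be confined to a square of side $n$. Fix the space-time frequency of the factor with the largest modulation, and call its spatial part $\zeta_*$. Write the other two spatial frequencies as $-\zeta_*/2\pm p$. By (\ref{res}),
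\[
|\Re(\zeta_*p^2)-\mathrm{const}|\lesssim L_{\rm med}+n .
\]

We claim that the admissible $p$ have measure $O(nL_{\rm med}^{1/2})$. This is clear if $n=1$. Otherwise $|\zeta_*|\ge n/2$, and in rotated coordinates the condition implies $|p_1p_2-C|\lesssim L_{\rm med}$ for some $C$. Such a point is within $O(L_{\rm med}^{1/2})$ of the curve $p_1p_2=C$. To see this, move the smaller coordinate if $|p|\ge L_{\rm med}^{1/2}$, and note that $C=O(L_{\rm med})$ otherwise. The curve consists of two monotone arcs. So the admissible set meets $O(nL_{\rm med}^{1/2})$ unit squares, which proves the claim.

The Cauchy-Schwarz inequality, (\ref{sym}) and $n\le N_1$ now give
\[
L_3^{-1/2}\|\cB(u_{N_1,L_1},u'_{N_2,L_2})_{N_3,L_3}\|_{L^2}\lesssim\varpi(L_{\max})L_{\rm med}^{-1/4}(L_1L_2)^{1/2}\|u_{N_1,L_1}\|_{L^2}\|u'_{N_2,L_2}\|_{L^2}.
\]
Summing separately over $L_3\ge\max(L_1,L_2)$ and over the remaining $L_3$, we get
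\[
\sum_{L_3}\varpi(L_{\max})L_{\rm med}^{-1/4}\lesssim\min(L_1,L_2)^{-1/8}.
\]
Thus one input is measured with $b=3/8$, and (\ref{time}) supplies the factor $T^{1/8}$. The sum over $N_1$ converges because $s_0>0$. The sum over $N_2\gtrsim N_3$ is bounded by Schur's test because $s>0$. This proves (\ref{bil}).
\end{proof}

\subsection{Conserved determinants}
For $\theta\in\mathbb C^2$ let $P(\zeta)=(\xi+\theta_1)^2+(\eta+\theta_2)^2-E$. Suppose that $P$ has no zero on $\Gamma$, and put $G=P(D)^{-1}$. Then
\begin{equation}\label{HS}
\|Gv\|_{HS}^2=\|v\|_{L^2}^2\int_\Gamma|P|^{-2}d\zeta ,
\end{equation}
so the regularized determinant $d_\theta(v)=\det_2(1+Gv)$ is an entire function on $L^2$. We recall from \cite{S} that $\det_2(1+Z)\neq0$ exactly when $1+Z$ is invertible, and that $\log\det_2(1+Z)=\sum_{j\ge2}(-1)^{j-1}\tr Z^j/j$ for $\|Z\|_{HS}<1$.

\begin{lemma}\label{cons}
The quantity $d_\theta(v(t))$ is constant along the solutions of Proposition \ref{lwp}.
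\end{lemma}

\begin{proof}
By approximation, it suffices to show that $d_\theta'(v)[\cN(v)]=0$ for $v\in H^\infty$. If $v$ is replaced by $\lambda v$, this expression is analytic in $\lambda$. So we may assume that $v$ is small.

Conjugate (\ref{triple}) by $e^{i\theta\cdot z}$. Then $\cL$ becomes $P+v$, and $A$ becomes $A_0+A_1$, where $A_0$ is a Fourier multiplier and $A_1=2w\cdot(\nabla+i\theta)$. Put $b=2\dv w$. The linear and quadratic parts of $\cN(v)$ are
\[
\cN_1=[A_0,v]+(A_1+b)P-PA_1,\qquad\cN_2=(A_1+b)v-vA_1 .
\]
The derivative of $\log d_\theta$ in the direction $\cN(v)$ equals $\sum_{j\ge1}(-1)^j(S_j+T_j)$, where
\[
S_j=\tr\big((Gv)^jG\cN_1\big),\qquad T_j=\tr\big((Gv)^jG\cN_2\big).
\]
Up to a constant factor, $S_1=\int m\,\omega\,|\hat v|^2d\zeta$ with $m(\zeta)=\int dp/(P(p)P(p+\zeta))$. This vanishes, because $m$ and $|\hat v|^2$ are even and $\omega$ is odd.

For $j\ge2$, each term of $S_j$ is a product of $H^\infty$ functions and Fourier multipliers of total order at most $-3$. Its trace is an absolutely convergent Fourier integral, invariant under cyclic permutations of the factors. As $A_0$ commutes with $G$, the term with $[A_0,v]$ contributes zero. The other two terms give
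\[
S_j=\tr\big((Gv)^{j-1}G(A_1+b)v\big)-\tr\big((Gv)^{j-1}GvA_1\big)=T_{j-1}.
\]
Hence the series telescopes to zero.
\end{proof}

\subsection{Control of high frequencies}
Fix a radial function $0\le\chi\in C_c^\infty(\{1/2<|\zeta|<2\})$ with $\sum_{N}\chi(\zeta/N)=1$ for $|\zeta|\ge1$. Put $e_N(v)=\int\chi(\zeta/N)|\hat v|^2d\zeta$.

\begin{lemma}\label{high}
For each $R>0$ there are constants $N_R$ and $C_R$ with the following property. If $v$ is a solution with $\|v(0)\|_{L^2}\le R$ and $\|v(t)\|_{L^2}\le R$, then
\[
|e_N(v(t))-e_N(v(0))|\le C_RN^{-1}\log^2N\qquad\text{for }N\ge N_R .
\]
\end{lemma}

\begin{proof}
For $\nu\in\Gamma$ with $|\nu|\sim N$ large, take
\[
\theta=(0,\tfrac12)+\tfrac12\nu+\tfrac i2r(\nu_2,-\nu_1),\qquad r=(1-4E/|\nu|^2)^{1/2}.
\]
In the variable $p=\zeta+i/2\in\Gamma'=\R\times(\Z+\frac12)$ the symbol is
\[
P=\Re P^0+ir\Im P^0=P^0\big(1+O(N^{-2})\big),\qquad P^0=\bar p\,(p+\nu).
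\]
Both $|p|$ and $|p+\nu|$ are at least $1/2$. So $P$ has no zeros, and $\int|P|^{-2}\lesssim N^{-2}\log N$. By (\ref{HS}) and the series for $\log\det_2$, we have for $\|v\|_{L^2}\le R$ and $N\ge N_R$
\begin{equation}\label{exp}
-\log|d_\theta(v)|=\frac12\Re\int m_\nu|\hat v|^2d\zeta+O_R(N^{-3}\log^2N),\qquad m_\nu(\zeta)=\int_{\Gamma'}\frac{dp}{P^0(p)P^0(p+\zeta)} .
\end{equation}

The antiperiodic function $f(z)=i/(4\pi\sinh(z/2))$ satisfies $\bar\partial f=\frac i2\delta$, so its Fourier transform on $\Gamma'$ is $1/p$. Partial fractions and Plancherel's theorem give
\begin{align*}
m_\nu(\zeta)&=\frac1{|\zeta|^2}\int_{\Gamma'}\overline{\Big(\frac1p-\frac1{p+\zeta}\Big)}\Big(\frac1{p+\nu}-\frac1{p+\nu+\zeta}\Big)dp\\
&=\int|f(z)|^2\,\frac{2-2\cos\zeta\cdot z}{|\zeta|^2}\,e^{-i\nu\cdot z}\,dx\,dy .
\end{align*}

We now average over $\nu$. Let $\varphi_N(\nu)=|\nu/N|^2\chi(\nu/N)$, let $\check\varphi_N$ be its inverse Fourier transform on $\R^2$, and put $h_N=\Delta\varphi_N$. Then $\int_\Gamma|h_N|\lesssim1$. By Poisson summation,
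\[
\int_\Gamma h_N(\nu)m_\nu(\zeta)\,d\nu=-\int_{\R^2}|z|^2|f(z)|^2\,\frac{2-2\cos\zeta\cdot z}{|\zeta|^2}\,\check\varphi_N(z)\,dx\,dy .
\]
Near the origin $|z|^2|f|^2=(4\pi^2)^{-1}+O(|z|^2)$. If $\varrho$ is the distance from $z$ to $2\pi i\Z$, then $|f|\lesssim1/\varrho$ and $2-2\cos\zeta\cdot z\le|\zeta|^2\varrho^2$. Replacing $|z|^2|f|^2$ by $(4\pi^2)^{-1}$ therefore produces an error $O(\int|z|^4|\check\varphi_N|)=O(N^{-4})$, uniformly in $\zeta$. Since $\varphi_N(0)=0$,
\[
\int_\Gamma h_Nm_\nu(\zeta)\,d\nu=\frac{\varphi_N(\zeta)}{2\pi^2|\zeta|^2}+O(N^{-4})=\frac{\chi(\zeta/N)}{2\pi^2N^2}+O(N^{-4}).
\]
Together with (\ref{exp}) this yields
\[
-4\pi^2N^2\int_\Gamma h_N(\nu)\log|d_{\theta(\nu)}(v)|\,d\nu=e_N(v)+O_R(N^{-1}\log^2N).
\]
The left-hand side is conserved by Lemma \ref{cons}.
\end{proof}

\section{Perturbation of the KdV soliton below the threshold}\label{below}
\begin{theorem}\label{stab}
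Let $\kappa^2+E<\pi^2/\ell^2$. There is $\delta_0>0$ such that the following holds. Let $v_0\in H^s$ for some $s>0$, and let $\|v_0-v_\kappa\|_{L^2}\le\delta\le\delta_0$. Then the solution is global, $v\in C(\R;H^s)$. Moreover, for every $t\in\R$ there is $a(t)\in\R$ such that $u(t)=v(\cdot+a(t),\cdot,t)-v_\kappa$ satisfies
\[
\|u(t)\|_{H^{-1}}\le C\delta,\qquad
\|u(t)\|_{H^\sigma}\le C_\sigma\Big(\|v_0-v_\kappa\|_{H^\sigma}+\delta^{(1-2\sigma)/3}|\log\delta|\Big)
\]
for all $\sigma\in[0,\frac12)$ with $\sigma\le s$. The constants $\delta_0$, $C$, $C_\sigma$ do not depend on $s$.
\end{theorem}

Throughout this section $\kappa^2+E<1/4$. We write $S=\sech\kappa x$ and $\Theta=\kappa\tanh\kappa x$, so that
\[
S'=-\Theta S,\qquad\Theta'=\kappa^2-\Theta^2=\kappa^2S^2=-v_\kappa/2 .
\]

\subsection{A Lyapunov functional}
Put $K_u=\jb D^{-1}u\jb D^{-1}$. Let $\cX$ be the real Hilbert space with norm
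\[
\|u\|_\cX^2=\|K_u\|_{HS}^2=\int m|\hat u|^2d\zeta,\qquad m(\zeta)=\int\frac{dp}{\jb p^2\jb{p+\zeta}^2}.
\]
We have $\jb\zeta^{-2}\log(2+|\zeta|)\lesssim m\lesssim1$. Thus $L^2\subset\cX\subset H^{-1}$. Because of the logarithm, multiplication by a test function is compact from $\cX$ to $H^{-1}$.

Take $\theta=(0,\alpha)$ and put $F_\alpha=-\log|d_\theta|$. The symbol is $P=\xi^2+a_\eta^2$, where $a_\eta^2=(\eta+\alpha)^2-E$ and $\Re a_\eta>0$. We use two values of $\alpha$:
\begin{itemize}
\item $\alpha=1/2$. Then $a_\eta^2\ge1/4-E>\kappa^2$.
\item $\alpha=\alpha_\varepsilon$, where $\alpha_\varepsilon^2=\kappa^2+E+\varepsilon$, $\Re\alpha_\varepsilon\ge0$ and $\varepsilon>0$ is small. Then $\Re a_\eta^2\ge\kappa^2+\varepsilon+(1-2\Re\alpha_\varepsilon)\eta^2$. By (\ref{thr}), $1-2\Re\alpha_\varepsilon$ has a positive lower bound.
\end{itemize}
In both cases $\Re P\gtrsim\jb\zeta^2$, so $\cG_\alpha=\jb DG\jb D$ is bounded uniformly in $\varepsilon$. Also $P(D)+v_\kappa$ is invertible, because $-\partial_x^2+v_\kappa\ge-\kappa^2$. Since $d_\theta(v)=\det_2(1+\cG_\alpha K_v)$, the functional $F_\alpha$ is real analytic near $v_\kappa$ in $\cX$. It is also translation invariant.

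The functions $e^{\pm ax}(\pm a-\Theta)$ are annihilated by $-\partial_x^2+v_\kappa+a^2$. The Green function of this operator on the diagonal is therefore
\[
\frac{a^2-\Theta^2}{2a(a^2-\kappa^2)}=\frac1{2a}-\frac{v_\kappa}{4a(a^2-\kappa^2)} .
\]
Summing over the transverse modes, we obtain
\begin{equation}\label{first}
F_\alpha'(v_\kappa)u=-\Re\tr\Big(\big((P+v_\kappa)^{-1}-G\big)u\Big)=c_\alpha\jb{v_\kappa,u},\qquad
c_\alpha=\frac1{8\pi}\Re\sum_{\eta\in\Z}\frac1{a_\eta(a_\eta^2-\kappa^2)} .
\end{equation}
Clearly $c_{1/2}>0$. As $\varepsilon\to0$ we have $c_{\alpha_\varepsilon}\to+\infty$: the term $\eta=0$ is of order $1/\varepsilon$, and the sum of the others stays bounded. Define
\[
\Phi=F_{1/2}-\mu F_{\alpha_\varepsilon},\qquad\mu=c_{1/2}/c_{\alpha_\varepsilon}.
\]
Then $\Phi$ is conserved and $\Phi'(v_\kappa)=0$. Let $\cH$ and $\cH_0$ be the Hessians of $\Phi$ at $v_\kappa$ and at $0$. They are formed from
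\[
F_\alpha''(0)[u,u]=\Re\tr(\cG_\alpha K_u)^2,\qquad F_\alpha''(v_\kappa)[u,u]=\Re\tr(\cR_\alpha K_u)^2,\qquad\cR_\alpha=(1+\cG_\alpha K_{v_\kappa})^{-1}\cG_\alpha .
\]
The operator $\cG_{1/2}$ is positive and invertible, and $\mu\to0$ as $\varepsilon\to0$. We may therefore fix $\varepsilon$ so that
\begin{equation}\label{H0}
\cH_0(u)\gtrsim\|u\|_\cX^2 .
\end{equation}

Next we show that
\begin{equation}\label{cpt}
u_j\rightharpoonup0\ \text{ in }\cX\quad\Longrightarrow\quad\cH(u_j)-\cH_0(u_j)\to0 .
\end{equation}
The operator $\cR_\alpha-\cG_\alpha$ is compact. Approximate it in norm by finite sums of rank-one operators $\jb{\,\cdot\,,\jb D\phi}g$ with $\phi\in C_c^\infty$. For each of them, $\|K_{u_j}\jb D\phi\|_{L^2}=\|\phi u_j\|_{H^{-1}}\to0$. Hence $\|(\cR_\alpha-\cG_\alpha)K_{u_j}\|_{HS}\to0$, and (\ref{cpt}) follows.

\subsection{The linearized equation}
The linearization of NV at the soliton is diagonalized by the operator
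\[
\cT u=\tfrac14\Delta u+E\partial_y^2\Delta^{-1}u+\partial_x(\Theta u)+\Theta^2u .
\]
It is bounded from $H^{-1}$ to $H^{-3}$ and preserves each transverse mode $e^{i\eta y}$.

\begin{lemma}\label{inter}
Let $u(t)\in H^\infty$ have finitely many transverse modes and solve the linearization of (\ref{NV}) at $v_\kappa(x-ct)$, written in the frame of the soliton. Then
\[
\cT u(t)=e^{-it(\omega(D)-cD_x)}\cT u(0).
\]
\end{lemma}

\begin{proof}
We work in the original frame, with $V=v_\kappa(x-ct)$, and evaluate $\Theta$ at $x-ct$. For $\beta^2=a^2+E$ put
\[
\psi=e^{ax+i\beta y+(8a^3+6Ea)t}(a-\Theta).
\]
Then $\cL\psi=0$. Using $\psi_{xx}=(V+a^2)\psi$ and $V_x=-2\Theta V$, we find
\[
A\psi=2V_x\psi+(8a^2+6E-4V)\psi_x=(8a^3+6Ea)\psi-c(\psi_x-a\psi)=\psi_t .
\]

Given $\zeta\in\Gamma\setminus\{0\}$, let $r^2=1-4E/|\zeta|^2$. Let $\psi_\pm$ be the solutions with parameters
\[
a_\pm=\tfrac12(-i\xi\pm\eta r),\qquad\beta_\pm=\tfrac12(-\eta\pm i\xi r).
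\]
We have $a_+a_-=-|\zeta|^2/4+E\eta^2/|\zeta|^2$ and $\sum_\pm(8a_\pm^3+6Ea_\pm)=i\omega(\zeta)$. Hence
\[
\psi_+\psi_-=e^{it\omega(\zeta)-i\zeta\cdot z}\big(a_+a_-+i\xi\Theta+\Theta^2\big),\qquad\int u\,\psi_+\psi_-=e^{it\omega(\zeta)}\widehat{\cT u}(\zeta).
\]

Linearizing (\ref{triple}) gives $\cN'(V)u=-A^\dagger u-uA-\dot A^\dagger\cL-\cL\dot A$, where $\dot A$ is the variation of $A$. Apply this to $\psi_+$, multiply by $\psi_-$ and integrate by parts. The terms with $\cL$ vanish, and
\[
\int(\cN'(V)u)\,\psi_+\psi_-=-\int u\,\partial_t(\psi_+\psi_-).
\]
The integration by parts is legitimate if $u$ is a Schwartz function with finitely many modes, because all products of derivatives of $\psi_+$ and $\psi_-$ are bounded and periodic in $y$. By density the identity extends to $u\in H^\infty$, as an identity in $L^2(d\xi)$ for each $\eta$. Thus $e^{it\omega}\widehat{\cT u}$ is constant in time. A translation by $ct$ gives the lemma.
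\end{proof}

The next lemma depends on (\ref{thr}) in an essential way.

\begin{lemma}\label{inj}
The kernel of $\cT$ in $H^{-1}$ is spanned by $\partial_xv_\kappa$ and $\partial_\kappa v_\kappa$. If $u\in H^\infty$ has only modes $|\eta|\le M$ and $\jb{u,v_\kappa}=\jb{u,\partial_xv_\kappa}=0$, then $\|u\|_{L^2}\le C_M\|\cT u\|_{L^2}$.
\end{lemma}

\begin{proof}
\emph{Modes $\eta\ne0$.} Here $\Delta=\partial_x^2-\eta^2$ is invertible, and we write $u=\Delta(Sg)$. Put $B=\Delta+\kappa^2$ and $J=2\partial_x\circ\Theta$. Since $S^{-1}\partial_xS=\partial_x-\Theta$,
\[
S^{-1}\Delta S=B-J,\qquad S^{-1}(\Delta+4\partial_x\circ\Theta+4\Theta^2)S=B+J,\qquad[B,J]+J^2=4\kappa^2\partial_x^2 .
\]
Therefore $4\cT\Delta(Sg)=S(B^2-4\kappa^2\partial_x^2-4E\eta^2)g$, that is,
\begin{equation}\label{fact}
4\cT\Delta(Sg)=S\,(\partial_x^2-b_+^2)(\partial_x^2-b_-^2)g,\qquad b_\pm^2=\kappa^2+\eta^2\pm2\eta\sqrt{\kappa^2+E}.
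\end{equation}
Since $|\eta|\ge1$ and $\kappa^2+E<1/4$, we have $\Re b_\pm^2>\kappa^2$. We may thus choose $\Re b_\pm>\kappa$.

If $u\in H^{-1}$ and $\cT u=0$, then $g$ is an exponential polynomial with exponents $\pm b_+,\pm b_-$, and $Sg\in L^2$. This forces $g=0$.

The fundamental solution of the operator acting on $g$ in (\ref{fact}) is $O(e^{-\kappa'|x|})$ for some $\kappa'>\kappa$, and so are its first two derivatives. Also $S(x)/S(x')\le e^{\kappa|x-x'|}$. By Young's inequality, $\cT$ has a bounded inverse on $L^2$ in this mode.

\emph{The mode $\eta=0$.} Here $4\cT(S^2g)=S^2(g''+2\kappa^2S^2g)$. The homogeneous solutions are $g_1=\tanh\kappa x$ and $g_2=\kappa x\tanh\kappa x-1$. They correspond to $\partial_xv_\kappa$ and $\partial_\kappa v_\kappa$.

Variation of constants from $x=0$ gives a right inverse of $\cT$. Its kernel is supported where $x'$ lies between $0$ and $x$, and there it is bounded by a multiple of
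\[
\frac{S^2(x)}{S^2(x')}\,\big|g_1(x')g_2(x)-g_1(x)g_2(x')\big|\lesssim e^{-2\kappa|x-x'|}(1+|x-x'|).
\]
So this right inverse is bounded on $L^2$. The two orthogonality conditions control the component of $u$ in the kernel, because $\jb{\partial_\kappa v_\kappa,v_\kappa}\neq0$ and $\partial_xv_\kappa$ is odd while $v_\kappa$, $\partial_\kappa v_\kappa$ are even.
\end{proof}

\subsection{Positivity of the Hessian}
We do not compute $\cH$. Instead we use that it is conserved by the linearized flow, which carries the perturbation away from the soliton to a region where $\cH$ agrees with $\cH_0$.

\begin{proposition}\label{coer}
There are $c_0,C>0$ such that $\cH(u)\ge c_0\|u\|_\cX^2-C\jb{u,v_\kappa}^2$ for all $u\in\cX$ with $(u,\partial_xv_\kappa)_\cX=0$.
\end{proposition}

\begin{proof}
Let $u\in H^\infty$ be real, with finitely many modes, and let $\jb{u,v_\kappa}=0$. Differentiate at $\lambda=0$ the solution with datum $v_\kappa+\lambda u$, and pass to the frame of the soliton. By Proposition \ref{lwp}, this gives a global solution $u(t)\in H^\infty$ of the linearized equation with the same modes.

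Conservation of $F_{1/2}$ at first order in $\lambda$ gives $\jb{u(t),v_\kappa}=0$, by (\ref{first}). Conservation of $\Phi$ at second order gives $\cH(u(t))=\cH(u)$, since $\Phi'(v_\kappa)=0$.

Subtract from $u(t)$ its $L^2$ projection on $\partial_xv_\kappa$, and call the result $\tilde u(t)$. This does not change $\cT u(t)$. By translation invariance it does not change $\cH(u(t))$ either. By Lemmas \ref{inter} and \ref{inj}, $\tilde u(t)$ is bounded in $L^2$.

For each $\eta$, the phase $\omega-c\xi$ is a nonconstant rational function of $\xi$. So $\cT\tilde u(t)\rightharpoonup0$ as $t\to\infty$, by the Riemann-Lebesgue lemma. Every weak limit of $\tilde u(t)$ thus lies in $\ker\cT$ and is orthogonal to $v_\kappa$ and $\partial_xv_\kappa$. Hence $\tilde u(t)\rightharpoonup0$. Now (\ref{cpt}), (\ref{H0}) and Lemma \ref{inter} give
\begin{equation}\label{pos}
\cH(u)=\lim_{t\to\infty}\cH_0(\tilde u(t))\gtrsim\liminf_{t\to\infty}\|\cT\tilde u(t)\|_{H^{-3}}^2=\|\cT u\|_{H^{-3}}^2 .
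\end{equation}
The constant does not depend on the number of modes. By density, (\ref{pos}) holds for all $u\in\cX$ with $\jb{u,v_\kappa}=0$.

Let $\cX_0$ be the subspace where $\jb{u,v_\kappa}=(u,\partial_xv_\kappa)_\cX=0$. Suppose that $u_j\in\cX_0$, $\|u_j\|_\cX=1$ and $\cH(u_j)\to0$. Pass to a weakly convergent subsequence with limit $u$. By (\ref{H0}) and (\ref{cpt}), $\cH$ is weakly lower semicontinuous, so $\cH(u)\le0$. Then $\cT u=0$ by (\ref{pos}), and $u=0$ by Lemma \ref{inj}. But then (\ref{cpt}) gives $\cH_0(u_j)\to0$, which contradicts (\ref{H0}).

Thus $\cH$ is coercive on $\cX_0$. The general case follows by subtracting a multiple of $v_\kappa$ from $u$, since $(v_\kappa,\partial_xv_\kappa)_\cX=0$.
\end{proof}

\subsection{Proof of Theorem \ref{stab}}
As long as $v(t)$ is close in $\cX$ to the set of translates of $v_\kappa$, choose $a(t)$ to minimize the distance. Then $(u,\partial_xv_\kappa)_\cX=0$ for $u=u(t)$. Conservation of $F_{1/2}$ and of $\Phi$ gives
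\[
|\jb{u,v_\kappa}|\lesssim\delta+\|u\|_\cX^2,\qquad\cH(u)\lesssim\delta^2+\|u\|_\cX^3 .
\]
By Proposition \ref{coer}, $\|u\|_\cX^2\lesssim\delta^2+\|u\|_\cX^3$. The distance is continuous in $t$. Hence $\|u(t)\|_{H^{-1}}\lesssim\|u(t)\|_\cX\lesssim\delta$ on the whole interval of existence.

Put $R=\|v_\kappa\|_{L^2}+1$, and consider a time at which $\|v(t)\|_{L^2}\le R$. For $K\ge N_R$ define the translation invariant seminorm $|u|_K=(\sum_{N\ge K}N^{2\sigma}e_N(u))^{1/2}$. Lemma \ref{high} gives
\[
|v(t)|_K\le|v_0|_K+C_\sigma K^{\sigma-1/2}\log K .
\]
Since $|v_\kappa|_K\lesssim K^{-1}$, we obtain
\[
\|u(t)\|_{H^\sigma}\lesssim|u(t)|_K+K^{1+\sigma}\|u(t)\|_{H^{-1}}\lesssim\|v_0-v_\kappa\|_{H^\sigma}+K^{\sigma-1/2}\log K+K^{1+\sigma}\delta .
\]
The choice $K\sim\delta^{-2/3}$ gives the stated bound.

For $\sigma=0$ and small $\delta_0$, this bound yields $\|v(t)\|_{L^2}\le R-\frac12$. By continuity, the hypothesis $\|v(t)\|_{L^2}\le R$ therefore holds on the whole interval of existence. For $\sigma=\min(s,\frac14)$ we then get a uniform bound in $H^\sigma$. By Proposition \ref{lwp} with $s_0=\sigma$, the solution is global. \qed

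\section{Perturbation of the KdV soliton at and above the threshold}\label{above}
\begin{theorem}\label{blow}
Let $\kappa^2+E\ge\pi^2/\ell^2$. There is a sequence of real data in $H^\infty$, converging to $v_\kappa$ in every $H^s$, for each of which the solution blows up at a finite time $T>0$. More precisely, there are finitely many points $z_j$ and constants $c_j>0$ such that, uniformly on the cylinder as $t\uparrow T$,
\begin{equation}\label{prof}
v(z,t)=\sum_j\frac1{\lambda_j(t)^2}\,Q\Big(\frac{z-z_j}{\lambda_j(t)}\Big)+O\big((T-t)^{-1/2}\big),\qquad\lambda_j(t)=c_j\sqrt{T-t}.
\end{equation}
Here $Q$ is the lump (\ref{Q}), and $|z-z_j|$ is the distance on the cylinder. In particular, $\|v(t)\|_{L^\infty}\sim(T-t)^{-1}$ and $\|v(t)\|_{L^2}\to\infty$. If $E\le0$, the data converge to $v_\kappa$ in the Schwartz topology.
\end{theorem}

\subsection{The Moutard transformation}
We need the following form of the double Moutard transformation of the zero solution (cf.\ \cite{TT,Ch}). We include a proof in order to fix the constants.

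Let $\psi$ be a complex solution of
\begin{equation}\label{free}
\Delta\psi+E\psi=0,\qquad\psi_t=8(\partial^3+\bar\partial^3)\psi .
\end{equation}
Write $[j,k]=\partial^j\bar\psi\,\partial^k\psi-\partial^k\bar\psi\,\partial^j\psi$, where a barred index stands for a power of $\bar\partial$. Put $\Sigma=8([0,3]-2[1,2])$. Differentiating and using $\partial\bar\partial\psi=-\frac E4\psi$, we get
\[
\partial\Sigma=8([0,4]-[1,3]),\qquad\partial\bar\Sigma=8([\bar3,1]-\tfrac E4[0,\bar2]).
\]
Hence
\begin{equation}\label{compat}
\partial(\Sigma+\bar\Sigma)=\partial_t[0,1].
\end{equation}

\begin{lemma}\label{mout}
Let $\tau$ be real, with $\tau_z=[0,1]$ and $\tau_t=\Sigma+\bar\Sigma$. Then $v=-2\Delta\log\tau$ and $w=24\partial^2\log\tau$ satisfy both equations in (\ref{NV}) wherever $\tau>0$.
\end{lemma}

\begin{proof}
Put $\phi=\log\tau$. It suffices to prove that
\begin{equation}\label{hir}
\bar\partial(\Sigma/\tau)=8\phi_{zzz\bar z}+48\phi_{zz}\phi_{z\bar z}+6E\phi_{zz}.
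\end{equation}
Indeed, applying $-8\partial$ and adding the complex conjugate turns (\ref{hir}) into (\ref{NV}).

We have $\Sigma=8\tau_{zzz}-24[1,2]$ and
\[
\tau_{\bar z}=[\bar1,0],\quad\tau_{zz}=[0,2],\quad\tau_{z\bar z}=[\bar1,1],\quad\tau_{zz\bar z}=[\bar1,2]-\tfrac E4[0,1],\quad\bar\partial[1,2]=-\tfrac E4[0,2].
\]
The difference of the two sides of (\ref{hir}), multiplied by $\tau^2$, is
\[
-\tau\big(24\bar\partial[1,2]+6E\tau_{zz}\big)+24\big(\tau_{\bar z}[1,2]+\tau_z\tau_{zz\bar z}-\tau_{zz}\tau_{z\bar z}\big)+6E\tau_z^2 .
\]
This equals $24([\bar1,0][1,2]-[\bar1,1][0,2]+[\bar1,2][0,1])$, which is zero by the Pl\"ucker relation.
\end{proof}

In real variables, the condition $\tau_z=[0,1]$ reads
\begin{equation}\label{grad}
\tau_x=2\Im(\bar\psi\psi_y),\qquad\tau_y=-2\Im(\bar\psi\psi_x).
\end{equation}

\subsection{A family of perturbed solitons}
Let $\alpha=\sqrt{\kappa^2+E}\ge1/2$. We may assume that there is an integer $n$ with
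\begin{equation}\label{n}
\alpha<n<2\alpha,\qquad(n-\alpha)^2\neq E .
\end{equation}
Indeed, this holds for all $\alpha>1/2$ outside a discrete set. Since $v_\kappa$ depends continuously on $\kappa$ in the Schwartz topology, the remaining values of $\kappa$, including the critical one, follow by a diagonal argument.

Put $\gamma=n-\alpha\in(0,\alpha)$ and $p^2=\gamma^2-E<\kappa^2$, and define
\[
X=x+(8\kappa^2+6E)t,\qquad Y=x+(8p^2+6E)t=X-8(\kappa^2-p^2)t .
\]
We distinguish two cases.
\begin{itemize}
\item[(a)] If $p^2>0$, take $p>0$ and $f(Y)=e^{pY}$, $J(Y)=e^{2pY}/(2p)$, $I=0$. This is always the case when $E\le0$.
\item[(b)] If $p^2=-q^2<0$, take $f(Y)=\cos qY$, $J(Y)=Y/2+\sin(2qY)/(4q)$, $I=q^2$.
\end{itemize}
In both cases $f''=p^2f$, $J'=f^2$ and $f'^2-p^2f^2=I$. The function
\[
\psi=e^{\kappa X+i\alpha y}+\varepsilon f(Y)e^{-i\gamma y}
\]
solves (\ref{free}). For a constant $C\in[1,2]$ define
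\begin{equation}\label{tau}
\tau=C+\frac\alpha\kappa e^{2\kappa X}+2\gamma\varepsilon^2\big(8It-J(Y)\big)+\frac{2\varepsilon}ne^{\kappa X}(\kappa f-f')(Y)\cos ny .
\end{equation}
This function is $2\pi$-periodic in $y$. It satisfies (\ref{grad}), because $\kappa^2-p^2=n(\alpha-\gamma)$.

By (\ref{compat}), $\tau_t-\Sigma-\bar\Sigma$ depends only on $t$, so we may compute it by averaging in $y$. The cross terms have mean zero. A single term $g(x,t)e^{i\beta y}$ of $\psi$, with $g$ real, contributes
\[
\beta\big((16\beta^2-10E)g^2-8g_x^2\big)
\]
to $\Sigma$. Hence the mean of $\Sigma+\bar\Sigma$ is
\[
2\alpha(8\kappa^2+6E)e^{2\kappa X}-2\gamma\varepsilon^2\big((8p^2+6E)f^2-8I\big).
\]
This is also the mean of $\tau_t$. So Lemma \ref{mout} applies.

For $\varepsilon=0$ and $t=0$ we obtain $\tau_0=C+(\alpha/\kappa)e^{2\kappa x}$, and $-2\Delta\log\tau_0$ is a translate of $v_\kappa$. Now let $\varepsilon>0$ be small, still at $t=0$.

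In case (a), $\tau/\tau_0-1$ is $O(\varepsilon)$ in the Schwartz topology, because $0<p<\kappa$.

In case (b), $\tau/\tau_0-1$ and its derivatives are $O(\varepsilon e^{-\kappa x})$ for $x\ge0$. For $x\le0$ we have $\tau\gtrsim1+\varepsilon^2|x|$, and all derivatives of $\tau-\tau_0$ of positive order are $O(\varepsilon^2+\varepsilon e^{\kappa x})$. Hence every derivative of $\log(\tau/\tau_0)$ of positive order is
\[
O\Big(\frac{\varepsilon^2}{1+\varepsilon^2|x|}+\varepsilon e^{-\kappa|x|}\Big),
\]
which is $O(\varepsilon)$ in $L^2$.

In both cases, therefore, $\tau>0$ at $t=0$, and after a translation $\|v(0)-v_\kappa\|_{H^s}=O(\varepsilon)$ for every $s$.

As $x\to+\infty$, $\tau$ is asymptotic to $(\alpha/\kappa)e^{2\kappa X}$. As $x\to-\infty$, it tends to $C$ in case (a) and grows linearly in case (b). These asymptotics are locally uniform in $t$. As long as $\tau>0$, the functions $v$ and $w$ are continuous in $t$ with values in $H^\infty$, by the same bounds as above. Hence $w$ is given by the Fourier multiplier, and $v$ is the solution of Proposition \ref{lwp}.

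\subsection{The mechanism of the blow-up}
By Sard's theorem, we can choose $C\in[1,2]$ so that $0$ is a regular value of $\tau$ as a function of $(x,y,t)$.

At the points with $X=0$ and $\cos ny=0$, formula (\ref{tau}) shows that $\tau\to-\infty$ as $t\to-\infty$. So there is $T>0$ such that $\tau>0$ for $-T<t\le0$, while $\tau(\cdot,-T)\ge0$ has a nonempty compact zero set. Let $z_j$ be one of these zeros. Then $\nabla\tau(z_j)=0$, and the choice of $C$ gives $\tau_t(z_j)>0$.

We claim that $\psi(z_j)=0$. Where $\psi\ne0$, the field $|\psi|^{-2}\nabla\tau$ is a rotated gradient of $2\arg\psi$, by (\ref{grad}). So $\dv(|\psi|^{-2}\nabla\tau)=0$ there. By the strong maximum principle, the nonconstant analytic function $\tau$ has no local minimum in this region. This proves the claim.

It follows from (\ref{grad}) that $\tau_{xx}=\tau_{yy}$ and $\tau_{xy}=0$ at $z_j$. It also follows that $\cos ny_j=\pm1$. Put $g=-\varepsilon f(Y)\cos ny_j$. On the line $y=y_j$,
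\[
\tau_x=2h\,(\alpha e^{\kappa X}+\gamma g),\qquad h=e^{\kappa X}-g .
\]
At $z_j$ we have $h=0$, the last factor equals $ne^{\kappa X}>0$, and $h_{xx}=(\kappa^2-p^2)e^{\kappa X}>0$. If $h_x\le0$ at $z_j$, then $\tau_x>0$ just to the left of $z_j$, which is impossible at a minimum. Hence $h_x>0$ and $\tau_{xx}(z_j)>0$. In particular, the zeros are isolated and therefore finite in number.

Now apply the symmetry $(z,t)\mapsto(-z,-t)$, which fixes $v_\kappa$. Near each zero,
\[
\tau=\tau_j+r,\qquad\tau_j=a_j(T-t)+b_j|z-z_j|^2,\qquad a_j,b_j>0 .
\]
By Taylor's formula, $\nabla^kr=O(\varrho^{3-k})$ for $k\le2$, where $\varrho^2=T-t+|z-z_j|^2$. Thus $\Delta\log(1+r/\tau_j)=O(\varrho^{-1})$ for small $\varrho$. On the other hand,
\[
-2\Delta\log\tau_j=\frac1{\lambda_j^2}\,Q\Big(\frac{z-z_j}{\lambda_j}\Big),\qquad\lambda_j^2=\frac{a_j}{b_j}(T-t).
\]
Away from the points $z_j$, the solution stays bounded up to time $T$. This proves (\ref{prof}) and completes the proof of Theorem \ref{blow}. \qed

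\medskip
In case (b) the perturbation decays only like $1/|x|$. However, orbital instability also holds for compactly supported perturbations. Given $M>0$, choose $t<T$ with $\|v(t)\|_{L^2}>M$, and approximate $v(0)-v_\kappa$ in $H^s$ by test functions. By Proposition \ref{lwp}, the corresponding solutions exist up to time $t$ and also have $L^2$ norm greater than $M$ at that time.

\section{Conclusion}\label{conc}
On the cylinder of period $\ell$, the line soliton (\ref{sol}) is orbitally stable in $L^2$ if and only if $\kappa^2+E<\pi^2/\ell^2$. In terms of the speed, the condition is $c>2E-8\pi^2/\ell^2$. For the three regimes of \cite{KK} this gives the following.
\begin{itemize}
\item \emph{Intermediate energies.} Whenever $E<\pi^2/\ell^2$, small solitons are stable and large solitons are unstable against blow-up in finite time. This proves the first two items of Conjecture 3 of \cite{KK} on the cylinder and locates the transition exactly. The solutions of Theorem \ref{blow} have the profile and the rate stated in the last item of that conjecture.
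\item \emph{Large positive energies.} For $E\ge\pi^2/\ell^2$ no line soliton is stable, however small. The first item of Conjecture 1 therefore fails on every fixed cylinder once $E$ is large.
\item \emph{Large negative energies.} For $E<0$ the stable solitons are exactly those with $\kappa^2<|E|+\pi^2/\ell^2$. The KP II behaviour predicted in Conjecture 2 holds in this range and fails beyond it.
\end{itemize}

Our theorems concern perturbations which are periodic in $y$, and we make no claim about localized perturbations on $\R^2$. Above the threshold we have shown that blow-up data accumulate at the soliton, but not that they are generic. The asymptotic stability of the solitons satisfying (\ref{thr}) and the stability of the lumps are not addressed here.

\begin{thebibliography}{99}
\bibitem{AG} J. Adams, A. Gr\"unrock, Low regularity local well-posedness for the zero energy Novikov-Veselov equation, arXiv:2111.04575.
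\bibitem{A} Y. Angelopoulos, Well-posedness and ill-posedness results for the Novikov-Veselov equation, arXiv:1307.4110.
\bibitem{Ch} J.-H. Chang, On the $N$-solitons solutions in the Novikov-Veselov equation, SIGMA 9 (2013), 006.
\bibitem{CCR} A. Chapouto, S. Correia, J. P. Ramos, Local well-posedness for the Novikov-Veselov equation at subcritical regularity, arXiv:2611.18046.
\bibitem{CMS} R. Croke, J. L. Mueller, A. Stahel, Transverse instability of plane wave soliton solutions of the Novikov-Veselov equation, arXiv:1304.1489.
\bibitem{G} P. G. Grinevich, Scattering transformation at fixed non-zero energy for the two-dimensional Schr\"odinger operator with potential decaying at infinity, Russian Math. Surveys 55 (2000).
\bibitem{IK} A. D. Ionescu, C. E. Kenig, Global well-posedness of the Benjamin-Ono equation in low-regularity spaces, J. Amer. Math. Soc. 20 (2007).
\bibitem{KK} A. Kazeykina, C. Klein, Numerical study of blow-up and stability of line solitons for the Novikov-Veselov equation, arXiv:1607.01987.
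\bibitem{KM} A. Kazeykina, C. Mu\~noz, Dispersive estimates for rational symbols and local well-posedness of the nonzero energy NV equation, I and II, J. Funct. Anal. 270 (2016) and J. Differential Equations 264 (2018).
\bibitem{KV} R. Killip, M. Vi\c san, Orbital stability of KdV multisolitons in $H^{-1}$, arXiv:2009.06746.
\bibitem{KVZ} R. Killip, M. Vi\c san, X. Zhang, Low regularity conservation laws for integrable PDE, Geom. Funct. Anal. 28 (2018).
\bibitem{KT} H. Koch, D. Tataru, Conserved energies for the cubic nonlinear Schr\"odinger equation in one dimension, Duke Math. J. 167 (2018).
\bibitem{M} S. V. Manakov, The method of the inverse scattering problem, and two-dimensional evolution equations, Uspekhi Mat. Nauk 31 (1976).
\bibitem{MT} T. Mizumachi, N. Tzvetkov, Stability of the line soliton of the KP-II equation under periodic transverse perturbations, Math. Ann. 352 (2012), 659--690.
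\bibitem{MP} M. Music, P. Perry, Global solutions for the zero-energy Novikov-Veselov equation by inverse scattering, arXiv:1502.02632.
\bibitem{NPT} A. Nachman, P. Perry, D. Tataru, Large data global well-posedness for the modified Novikov-Veselov system, arXiv:2511.21564.
\bibitem{RT} F. Rousset, N. Tzvetkov, Stability and instability of the KdV solitary wave under the KP-I flow, Comm. Math. Phys. 313 (2012).
\bibitem{S} B. Simon, Trace Ideals and Their Applications, 2nd ed., AMS, 2005.
\bibitem{TT} I. A. Taimanov, S. P. Tsarev, Blowing up solutions of the Veselov-Novikov equation, Dokl. Math. 77 (2008).
\bibitem{NV} A. P. Veselov, S. P. Novikov, Finite-gap two-dimensional potential Schr\"odinger operators. Explicit formulas and evolution equations, Soviet Math. Dokl. 30 (1984).
\bibitem{Y} Y. Yamazaki, Stability of the line soliton of the Kadomtsev-Petviashvili-I equation with the critical traveling speed, arXiv:1710.10115.
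\bibitem{Z} V. E. Zakharov, Instability and nonlinear oscillations of solitons, JETP Lett. 22 (1975).
\end{thebibliography}
\end{document}
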